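\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\BB}{{\mathfrak B}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\sa}{\sigma}
\newcommand{\vep}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\iy}{\infty}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Dimension-Free Inequalities of Different Metrics]
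{Sharp Dimension-Free Polynomial Inequalities of Different Metrics
on the Cube and Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\|P\|_q\le(2q/p-1)^{n/2}\|P\|_p$, $1\le p<q<\iy$, for polynomials of degree at most $n$ on the solid or discrete cube of any dimension, with coefficients in any Banach space. The base $\sqrt{2q/p-1}$ is best possible already for real polynomials. In particular, the best base in the $L_1$--$L_2$ inequality on $\{-1,1\}^m$ is $\sqrt3$. For the Gaussian measure and for the ball with a Gegenbauer-type weight, the same base is sharp for all $0<p<q<\iy$. We also find the exponential asymptotics of the sharp constants on the cube when the degree is proportional to the dimension.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}
\noindent
This paper deals with sharp constants in Nikolskii-type inequalities for algebraic polynomials of many variables. Ganzburg \cite{G} described their behaviour on the $m$-dimensional cube and ball when $m$ is fixed and the degree grows. We allow the dimension to be arbitrary and find the exact exponential rate of these constants.
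\vspace{.12in}\\
\textbf{Notation.}
Let $Q^m:=[-1,1]^m$, let $\BB^m$ be the Euclidean unit ball in $\R^m$, and let $\T$ be the unit circle in $\CC$. The harmonic measure on $\T$ of a point $r\in(0,1)$ is
\[
d\omega_r(z):=\frac{1-r^2}{|z-r|^2}\,\frac{|dz|}{2\pi},
\]
and $H^1,\,H^\iy$ are the Hardy spaces in the unit disk.

All weights are normalized to be probability measures. We write $\sa$ for the uniform measure on $[-1,1]$, $\be$ for the uniform measure on $\{-1,1\}$, and $\g$ for the standard Gaussian measure on $\R$. The product of $m$ copies of a measure $\mu$ is $\mu^m$. Thus $\sa^m$ corresponds to the nonweighted cube $Q^m$ and $\be^m$ to the discrete cube $\{-1,1\}^m$. Given $\la\ge0$, the measure $\nu_{m,\la}$ on $\BB^m$ has density proportional to $(1-|x|^2)^{\la-1/2}$.

Throughout, $X$ is a complex Banach space, and $\PP_{n,m}(X)$ is the set of polynomials in $m$ variables of total degree at most $n$ with coefficients in $X$. Only finitely many coefficients occur at a time, so we may assume that $\dim X<\iy$. We put $\|F\|_{L_p(\nu)}:=(\int\|F\|_X^p\,d\nu)^{1/p}$, with the usual modification for $p=\iy$. The letter $C$ stands for positive constants that do not depend on $n$, $m$, or $X$ and may change from line to line. Finally, for $0<p<q<\iy$ we set
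\[
R=R(p,q):=\sqrt{\frac{2q}{p}-1},\qquad
\theta=\theta(p,q):=\frac14+\frac1{2p}+\frac1{2q}.
\]
\textbf{Inequalities of Different Metrics.}
For a probability measure $\nu$ on $\R^m$, the scalar and vector sharp constants are
\[
\NN_{p,q}(n,\nu):=\sup_{P\in\PP_{n,m}(\CC)}
\frac{\|P\|_{L_q(\nu)}}{\|P\|_{L_p(\nu)}},\qquad
\NN^*_{p,q}(n,\nu):=\sup_X\sup_{P\in\PP_{n,m}(X)}
\frac{\|P\|_{L_q(\nu)}}{\|P\|_{L_p(\nu)}}.
\]
Quotients $0/0$ are omitted from all such suprema. Clearly $\NN_{p,q}\le\NN^*_{p,q}$, and for $q=\iy$ a norming functional shows that the two constants are equal.

Ganzburg \cite{G} proved that for fixed $m$ and $p\in[1,\iy)$, the constants $\NN_{p,\iy}$ for Gegenbauer-type weights on $Q^m$ and $\BB^m$ are asymptotic to a power of $n$ times a sharp constant for entire functions of exponential type. He computed the constants for the ball when $p=2$. For other $p$ such constants are hard to find; see the survey \cite{Go1}. The case $p=1$ has recently been analysed in \cite{BORS,GRR}, and the behaviour of the limit constant as $m\to\iy$ was studied in \cite{DGT,Go2}. In all these results the degree tends to infinity first.

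In probability theory and in the analysis of Boolean functions the dimension is typically much larger than the degree, and the estimates needed are of the form
\begin{equation}\label{E1.1}
\|P\|_{L_q(\nu)}\le K^n\|P\|_{L_p(\nu)},\qquad P\in\PP_{n,m}(X),
\end{equation}
with a base $K=K(p,q)$ independent of $m$. For convex bodies, dimension-free estimates go back to Bourgain \cite{Bou}. Carbery and Wright \cite{CW} proved \eqref{E1.1} for all log-concave measures with $K=Cq/p$.

For $\nu=\be^m$ or $\g^m$ and $X=\CC$, the hypercontractive inequalities of Bonami \cite{Bon} and Nelson \cite{N} give $K(2,q)=\sqrt{q-1}$. Hermite polynomials show that this base is sharp (see \cite{LC}). Passing to powers of $P$, one obtains $K(p,q)=R(p,q)$ when $p$ is an even integer. To our knowledge, the best base has not been found for any other $p$.

The most studied case is $p=1$, $q=2$, $\nu=\be^m$, $X=\CC$. The classical base here is $e$ \cite[Theorem 9.22]{OD}, and Eskenazis and Ivanisvili \cite{EI} lowered it to $2.69076$. As far as we are aware, later work (see \cite{IX}) has left a gap between $\sqrt3$ and about $2.4$. For an arbitrary $X$ and $1<p<q$, the results of \cite{EI} give the base $(\sqrt{q-1}+\sqrt{q-p})/\sqrt{p-1}$. Homogeneous polynomials form a smaller class with its own constants \cite{IT}, and we do not treat them separately. For $p=2$, Kirshner and Samorodnitsky \cite{KS} determined the exponential order of the sharp constant on the discrete cube as a function of both $n$ and $m$.

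In this paper we find the best base in \eqref{E1.1} for the cube, the discrete cube, the ball, and the Gaussian measure, and we extend the result of \cite{KS} to all $p\ge1$.
\vspace{.12in}\\
\textbf{Main Results and Remarks.}
We begin with the cube.

\begin{theorem}\label{T1.1}
Let $1\le p<q<\iy$, and let $\mu=\sa$ or $\mu=\be$. Then for all $m,n\in\N$, every Banach space $X$, and every $P\in\PP_{n,m}(X)$,
\begin{equation}\label{E1.2}
\|P\|_{L_q(\mu^m)}\le\left(\frac{2q}{p}-1\right)^{n/2}\|P\|_{L_p(\mu^m)}.
\end{equation}
Moreover, $\liminf_{m\to\iy}\NN_{p,q}(n,\mu^m)\ge C(p,q)\,n^{-\theta}R^n$, so that
\[
\lim_{n\to\iy}\Big(\sup_m\NN_{p,q}(n,\mu^m)\Big)^{1/n}=\sqrt{2q/p-1}.
\]
\end{theorem}

In particular, $\|P\|_{L_2(\be^m)}\le3^{n/2}\|P\|_{L_1(\be^m)}$, and $3$ cannot be replaced by a smaller number. For the ball and the Gaussian measure, all positive exponents are allowed.

\begin{theorem}\label{T1.2}
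Let $0<p<q<\iy$ and $\la\ge0$. Then for all $m,n\in\N$,
\begin{equation}\label{E1.3}
\NN^*_{p,q}(n,\g^m)\le R^n,\qquad
\NN^*_{p,q}(n,\nu_{m,\la})\le2^{1/p-1/q}R^n.
\end{equation}
Moreover, both $\NN_{p,q}(n,\g^m)$ and $\liminf_{m\to\iy}\NN_{p,q}(n,\nu_{m,\la})$ are at least $C(p,q)\,n^{-\theta}R^n$.
\end{theorem}

The proof of Theorem \ref{T1.1} rests on limit equalities that hold for every product weight $\mu^m$ on $Q^m$. Given a probability measure $\mu$ on $[-1,1]$ and $r\in[0,1)$, we introduce the univariate sharp constant
\begin{equation}\label{E1.4}
\La^*(r):=\sup\frac{\big\|\sum_{n=0}^dr^nP_n\big\|_{L_q(\mu)}}
{\max_{z\in\T}\big\|\sum_{n=0}^dz^nP_n\big\|_{L_p(\mu)}}\in[1,\iy].
\end{equation}
The supremum is taken over all $X$, all $d$, and all $P_n\in\PP_{n,1}(X)$. We denote by $\La(r)$ the same supremum for $X=\CC$.

\begin{theorem}\label{T1.3}
Let $\mu$ be a probability measure on $[-1,1]$ and $1\le p<q\le\iy$. Then
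\begin{equation}\label{E1.5}
\NN^*_{p,q}(n,\mu^m)\le r^{-n}\La^*(r)^m,\qquad
m\in\N,\quad n\ge0,\quad 0<r<1.
\end{equation}
This estimate is asymptotically exact in the following two senses:
\begin{align}
\lim_{m\to\iy}\NN^*_{p,q}(\lfloor\al m\rfloor,\mu^m)^{1/m}
&=\inf_{0<r<1}r^{-\al}\La^*(r),\qquad \al>0,\label{E1.6}\\
\lim_{n\to\iy}\Big(\sup_m\NN^*_{p,q}(n,\mu^m)\Big)^{-1/n}
&=\sup\{r\in[0,1):\La^*(r)=1\}.\label{E1.7}
\end{align}
If $\La=\La^*$, which is always the case for $q=\iy$, then \eqref{E1.6} and \eqref{E1.7} also hold for the scalar constants $\NN_{p,q}$.
\end{theorem}

For the discrete cube the univariate problem can be solved.

\begin{theorem}\label{T1.4}
Let $\mu=\be$ and $1\le p<q\le\iy$. Then
\begin{equation}\label{E1.8}
\La(r)=\La^*(r)=\max_{0\le w\le r}
\left(\frac{\|1+wrx\|^2_{L_{2q/p}(\be)}}{1+w^2}\right)^{1/p},\qquad 0<r<1.
\end{equation}
Consequently, $\lim_{m\to\iy}\NN_{p,q}(\lfloor\al m\rfloor,\be^m)^{1/m}=\inf_{0<r<1}r^{-\al}\La(r)$ for every $\al>0$.
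\end{theorem}

Our last result is an application of the case $p=1$.

\begin{theorem}\label{T1.5}
Let $\nu$ be one of the measures $\sa^m,\,\be^m,\,\g^m,\,\nu_{m,\la}$, and let $n\in\N$.\\
(a) If a real polynomial $P$ of degree at most $n$ is not constant on the support of $\nu$, then
\[
\nu\Big\{P>\int P\,d\nu\Big\}\ge\exp\big(-n-3n^{1/3}\big).
\]
(b) Every measurable set $E$ with $\nu(E)>1-\exp(-n-3n^{1/3})$ contains the nodes of a cubature formula for $\nu$ that has positive weights and is exact on $\PP_{n,m}(\CC)$.\\
(c) There is an absolute constant $C$ such that, for every $n$ and all sufficiently large $m$, both (a) and (b) become false if $-3n^{1/3}$ is replaced by $Cn^{1/3}$.
\end{theorem}

\begin{remark}\label{R1.6}
For $\nu=\be^m$ the standard bound in (a) is $e^{-2n}/4$ \cite[Theorem 9.24]{OD}. In this case a cubature formula as in (b) is an $n$-wise independent distribution. Austrin and H{\aa}stad \cite{AH} showed that a set supports such a distribution if its complement has measure at most $K^{-n}$ for a large constant $K$. By Theorem \ref{T1.5}, the critical base is $e$.
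\end{remark}

\begin{remark}\label{R1.7}
Theorems \ref{T1.1} and \ref{T1.2} determine the dimension-free constants up to a power of $n$, not exactly. Their main content is the upper estimates. The lower ones come from dilated Hermite polynomials, and we claim no priority for them.

On the discrete cube some restriction on $p$ is necessary: the polynomial $\prod_{j=1}^n(1+x_j)$ gives the ratio $2^{n(1/p-1/q)}$, which exceeds $R^n$ for small $p$. We do not know whether \eqref{E1.2} holds for $\mu=\sa$ and $p<1$.

Theorem \ref{T1.3} applies to every Jacobi weight. In that case $\La^*(r)\le\sum_nr^n\NN_{p,\iy}(n,\mu)<\iy$, but we have no general formula for $\La^*$.
\end{remark}

Theorem \ref{T1.3} is proved in Section \ref{S2}, Theorems \ref{T1.1} and \ref{T1.4} in Section \ref{S3}, Theorem \ref{T1.2} in Section \ref{S4}, and Theorem \ref{T1.5} in Section \ref{S5}.

Inequality \eqref{E1.1} does not lend itself to induction on $m$. The usual substitute, hypercontractivity of a linear operator, gives nothing at $p=1$. We use instead an inequality for generating functions $\sum z^nP_n$, which passes to products without loss. The key step, Lemma \ref{L2.2}, is a variant of the duality theorem for complex interpolation of families of norms \cite{CCRSW}. A complex parameter and the maximum principle were used in moment comparison earlier in \cite{IT,EI}.

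For the ball we average $\log\|P\|$ over ellipses. This combines the rotation argument of Maurey and Pisier \cite{P} with the Bernstein--Walsh argument. The averaging operators are Gaussian analogues of the generalized translations that are applied in \cite{G} to $P$ itself.

\section{Generating Polynomials and Product Weights.
Proof of Theorem \ref{T1.3}}\label{S2}
\noindent
In this section $\mu$ is a probability measure on $[-1,1]$, $1\le p<q\le\iy$, and $0<r<1$. Let $\GG_m(X)$ be the set of all \emph{generating polynomials}
\[
f(z,x)=\sum_{n=0}^dz^nP_n(x),\qquad P_n\in\PP_{n,m}(X),\quad d\ge0,
\]
and put $[f]:=\max_{z\in\T}\|f(z,\cdot)\|_{L_p(\mu^m)}$. The Cauchy formula and the Minkowski inequality give
\begin{equation}\label{E2.1}
\|P_n\|_{L_p(\mu^m)}\le[f],\qquad 0\le n\le d.
\end{equation}
We first enlarge the class of functions in \eqref{E1.4}.

\begin{lemma}\label{L2.1}
Let $F(z,y)=\sum_{j=0}^dz^jy^jh_j(z)$, where the $h_j$ are bounded analytic $X$-valued functions in the unit disk. If $\La^*(r)<\iy$, then
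\[
\|F(r,\cdot)\|_{L_q(\mu)}\le\La^*(r)\esssup_{z\in\T}\|F(z,\cdot)\|_{L_p(\mu)}.
\]
For $X=\CC$ the same holds with $\La$ in place of $\La^*$.
\end{lemma}

\begin{proof}
The coefficient of $z^n$ in $F$ has degree at most $n$ in $y$. Hence the Fej\'er means of $F$ in the variable $z$ belong to $\GG_1(X)$. They are averages of rotations of $F$, so they do not increase the essential supremum. At $z=r$ they converge to $F(r,y)$ uniformly for $y\in[-1,1]$.
\end{proof}

The next lemma transforms a module of vector polynomials into analytic functions with values in a single Banach space. Here $\ell_\iy^N$ is $\CC^N$ with the maximum norm.

\begin{lemma}\label{L2.2}
Let $E$ be a finite-dimensional complex vector space with two norms $\|\cdot\|_0$ and $\|\cdot\|_1$. Let $\MM$ be a linear space of $E$-valued polynomials in $z$ such that $z\MM\subseteq\MM$ and
\[
\|g(r)\|_1\le K\max_{z\in\T}\|g(z)\|_0,\qquad g\in\MM.
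\]
Then for every $\vep>0$ there are $N\in\N$ and a linear map $L$ from $\MM$ to the bounded analytic $\ell_\iy^N$-valued functions in the unit disk such that, for all $g\in\MM$,
\begin{itemize}
\item[(i)] $L(zg)=zLg$;
\item[(ii)] $\|(Lg)(z)\|_{\ell_\iy^N}\le\|g(z)\|_0$ for almost all $z\in\T$;
\item[(iii)] $\|g(r)\|_1\le(1+\vep)(K+\vep)\|(Lg)(r)\|_{\ell_\iy^N}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $l$ be a linear functional on $E$ with $|l(e)|\le\|e\|_1$. The functional $g\mapsto l(g(r))$ has norm at most $K$ on $\MM$, viewed as a subspace of $C(\T;(E,\|\cdot\|_0))$. By the Hahn--Banach and Riesz theorems, there is an $E^*$-valued measure $\tau$ on $\T$ such that
\[
l(g(r))=\int_\T\langle g,d\tau\rangle,\qquad g\in\MM,
\]
and the total variation of $\tau$ in the dual norm $\|\cdot\|_0^*$ is at most $K$. Let $k(z)\,d\omega_r(z)$ be the absolutely continuous part of $\tau$. Then $\int\|k\|_0^*\,d\omega_r\le K$.

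Fix $g\in\MM$ and put $h(z):=\langle g(z),k(z)\rangle$. The polynomials $z^j(z-r)g$, $j\ge0$, belong to $\MM$ and vanish at $r$. So the scalar measure $(z-r)\langle g,d\tau\rangle$ annihilates all $z^j$, $j\ge0$. By the F. and M. Riesz theorem (see \cite[Ch.~II]{Ga}), it is absolutely continuous. Therefore $\langle g,d\tau\rangle=h\,d\omega_r$. Since
\[
(z-r)\,d\omega_r(z)=\frac{(1-r^2)z}{1-rz}\,\frac{|dz|}{2\pi},
\]
the Fourier coefficients of $h(z)/(1-rz)$ with negative indices vanish. Thus $h\in H^1$ and $h(r)=\int h\,d\omega_r=l(g(r))$.

Let $\Phi$ be an outer function with $|\Phi|=\|k\|_0^*+\vep$ almost everywhere on $\T$. Then $1/\Phi\in H^\iy$, and $|\Phi(r)|\le K+\vep$ by the Jensen inequality. We set $L_lg:=h/\Phi\in H^1$. The boundary values satisfy $|L_lg|\le\|g\|_0$, so $L_lg\in H^\iy$. Furthermore, $L_l$ is linear, $L_l(zg)=zL_lg$, and
\[
|l(g(r))|\le(K+\vep)|(L_lg)(r)|.
\]
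It remains to choose functionals $l_1,\ldots,l_N$ as above with $\|e\|_1\le(1+\vep)\max_i|l_i(e)|$ on $E$, and to put $L:=(L_{l_1},\ldots,L_{l_N})$.
\end{proof}

\begin{proposition}\label{P2.3}
If $\La^*(r)<\iy$, then for every $m\in\N$, every $X$, and every $f\in\GG_m(X)$,
\begin{equation}\label{E2.2}
\|f(r,\cdot)\|_{L_q(\mu^m)}\le\La^*(r)^m[f].
\end{equation}
\end{proposition}

\begin{proof}
For $m=1$ this is definition \eqref{E1.4}. Assume that \eqref{E2.2} holds in dimension $m-1$. Let $f\in\GG_m(X)$ have degree at most $d$ in $z$, and write $x=(x',y)\in\R^{m-1}\times\R$.

Let $E$ be the space $\PP_{d,m-1}(X)$ modulo equality $\mu^{m-1}$-almost everywhere, with
\[
\|\cdot\|_0:=\|\cdot\|_{L_p(\mu^{m-1})},\qquad
\|\cdot\|_1:=\|\cdot\|_{L_q(\mu^{m-1})}.
\]
Let $\MM$ consist of the elements of $\GG_{m-1}(X)$ of degree at most $d$ in $x'$, regarded as $E$-valued polynomials in $z$. Then $z\MM\subseteq\MM$. By the induction hypothesis, Lemma \ref{L2.2} applies with $K=\La^*(r)^{m-1}$. Let $L$ be the map it provides.

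The coefficient of $z^ny^j$ in $f$ vanishes for $j>n$, and otherwise it has degree at most $n-j$ in $x'$. Hence
\[
f(z,x',y)=\sum_{j=0}^dz^jy^jg_j(z,x'),\qquad g_j\in\MM.
\]
Put $F(z,y):=\sum_{j=0}^dz^jy^j(Lg_j)(z)$. By (i), for each fixed $y$ the function $F(\cdot,y)$ is the image of $f(\cdot,\cdot,y)\in\MM$ under $L$. Therefore (ii) and the Fubini theorem give
\[
\|F(z,\cdot)\|_{L_p(\mu)}\le\|f(z,\cdot)\|_{L_p(\mu^m)}\le[f]
\]
for almost all $z\in\T$. By (iii) and Lemma \ref{L2.1},
\[
\|f(r,\cdot)\|_{L_q(\mu^m)}
\le(1+\vep)(K+\vep)\|F(r,\cdot)\|_{L_q(\mu)}
\le(1+\vep)(K+\vep)\La^*(r)[f].
\]
Letting $\vep\to0$ completes the induction.
\end{proof}

The converse estimates are the same in the scalar and vector cases. In the rest of the section, the pair $(M(n,m),\,D(r))$ denotes either $(\NN_{p,q}(n,\mu^m),\,\La(r))$ or $(\NN^*_{p,q}(n,\mu^m),\,\La^*(r))$. Tensor products of Banach spaces carry the injective norm, for which $\|a\otimes b\|=\|a\|\|b\|$. Considering the products $P(x)\otimes Q(y)$, we see that
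\begin{equation}\label{E2.3}
M(n+n',m+m')\ge M(n,m)\,M(n',m').
\end{equation}
In addition, $M$ is nondecreasing in $n$ and $M(0,m)=1$.

\begin{lemma}\label{L2.4}
Let $0<\rho\le1$ and $K>0$. If $M(n,m)\le K^m\rho^{-n}$ for all $n$ and $m$, then $D(r)\le K$ for $0<r<\rho$.
\end{lemma}

\begin{proof}
Let $f\in\GG_1(X)$ and $[f]=1$, where $X=\CC$ in the scalar case. The product $f(z,x_1)\otimes\cdots\otimes f(z,x_m)=\sum_nz^nP_n(x)$ is a generating polynomial, and $\|P_n\|_{L_p(\mu^m)}\le1$ by \eqref{E2.1}. Hence
\[
\|f(r,\cdot)\|_{L_q(\mu)}^m\le\sum_nr^nM(n,m)\le\frac{K^m}{1-r/\rho}.
\]
Now take $m$th roots and let $m\to\iy$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.3}]
\textbf{Step 1.} Inequality \eqref{E1.5} is \eqref{E2.2} for $f(z,x)=z^nP(x)$. Thus in the vector case, and also in the scalar case if $\La=\La^*$, we have
\begin{equation}\label{E2.4}
M(n,m)\le r^{-n}D(r)^m.
\end{equation}
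For $q=\iy$ the equality $\La=\La^*$ follows by composing $f$ with a functional that norms $f(r,x_0)$, where $x_0$ is a maximum point of $\|f(r,\cdot)\|$ on the support of $\mu$.

\textbf{Step 2.} By \eqref{E2.3} and the Fekete lemma, the limit
\[
\vphi(\al):=\lim_{m\to\iy}\frac{\log M(\lfloor\al m\rfloor,m)}m
=\sup_m\frac{\log M(\lfloor\al m\rfloor,m)}m\in[0,\iy]
\]
exists for every $\al\ge0$. By \eqref{E2.4}, $e^{\vphi(\al)}\le\inf_rr^{-\al}D(r)$. To prove the opposite inequality, we fix $\al>0$ and may assume that $\vphi(\al)<\iy$.

The function $\vphi$ is nondecreasing and $\vphi(0)=0$. By \eqref{E2.3}, it is midpoint concave. It follows that $\vphi$ is finite and concave on $[0,\iy)$. So it has a supporting line at $\al$, whose slope we write as $\log(1/\rho)$ with $0<\rho\le1$. Then
\[
M(n,m)\le e^{m\vphi(n/m)}\le\big(\rho^\al e^{\vphi(\al)}\big)^m\rho^{-n}
\]
for all $n$ and $m$. Lemma \ref{L2.4} gives $r^{-\al}D(r)\le(\rho/r)^\al e^{\vphi(\al)}$ for $r<\rho$. Letting $r\to\rho$, we obtain \eqref{E1.6}.

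\textbf{Step 3.} The sequence $M_n:=\sup_mM(n,m)$ is nondecreasing and supermultiplicative. Hence $M_n^{-1/n}$ tends to $\rho:=\inf_{n\ge1}M_n^{-1/n}\in[0,1]$. If $D(r)=1$, then $r\le\rho$ by \eqref{E2.4}. If $0<r<\rho$, then $D(r)=1$ by Lemma \ref{L2.4} with $K=1$. Since $D(0)=1$ by \eqref{E2.1}, this proves \eqref{E1.7}.
\end{proof}

\section{The $m$-dimensional Cube.
Proofs of Theorems \ref{T1.1} and \ref{T1.4}}\label{S3}
\noindent
We need two lemmas. The first is a sharp inequality for a pair of analytic functions that agree at the origin.

\begin{lemma}\label{L3.1}
Let $1\le p<\iy$, and let $f_+$ and $f_-$ be $X$-valued polynomials in $z$ such that $f_+(0)=f_-(0)$ and $\|f_+\|^p+\|f_-\|^p\le2$ on $\T$. Then for $0<r<1$ and $0\le w\le r$,
\begin{equation}\label{E3.1}
\frac{1+w/r}{1+wr}\,\|f_+(r)\|^p+\frac{1-w/r}{1-wr}\,\|f_-(r)\|^p\le2.
\end{equation}
\end{lemma}

\begin{proof}
The functions $u_\pm(z):=(1\pm wz)^{-2/p}f_\pm(z)$ are analytic in a neighbourhood of the closed unit disk, and $u_+(0)=u_-(0)$. Put
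\[
b(z):=\frac wr(1-rz)\Big(1-\frac rz\Big),\qquad
c_\pm:=(1\pm wr)\Big(1\pm\frac wr\Big).
\]
Then $c_+>0$ and $c_-\ge0$. For $z\in\T$ we have $b(z)=(w/r)|1-rz|^2\ge0$ and
\begin{equation}\label{E3.2}
c_+-b(z)=|1+wz|^2,\qquad c_-+b(z)=|1-wz|^2.
\end{equation}
Consider the function
\[
g:=u_++\frac{b}{c_+}\,(u_--u_+).
\]
It is analytic, since the simple pole of $b$ at the origin is cancelled. Also $g(r)=u_+(r)$, since $b(r)=0$. By \eqref{E3.2}, $0\le b\le c_+$ on $\T$, so $g(z)$ is a convex combination of $u_+(z)$ and $u_-(z)$ there. The convexity of $\|\cdot\|^p$ and \eqref{E3.2} show that on $\T$
\begin{align*}
c_+\|g\|^p+c_-\|u_-\|^p
&\le(c_+-b)\|u_+\|^p+(c_-+b)\|u_-\|^p\\
&=\|f_+\|^p+\|f_-\|^p\le2.
\end{align*}
The left-hand side is subharmonic in the disk, so it is at most $2$ at $z=r$. This is \eqref{E3.1}.
\end{proof}

The second lemma provides the lower estimates in Theorems \ref{T1.1} and \ref{T1.2}. Let $H_n$ be the monic Hermite polynomials, orthogonal with respect to $\g$. They satisfy $H_{k+1}(y)=yH_k(y)-kH_{k-1}(y)$ and $H_n'=nH_{n-1}$.

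\begin{lemma}\label{L3.2}
Let $0<p<q<\iy$, $n\in\N$, and $h_n(x):=H_n(\sqrt{2/p}\,x)$. Then
\[
\|h_n\|_{L_q(\g)}\ge C(p,q)\,n^{-\theta}R^n\|h_n\|_{L_p(\g)}.
\]
\end{lemma}

\begin{proof}
Let $y\ge2\sqrt n$ and $a(s):=(y+\sqrt{y^2-4s})/2$ for $0\le s\le n$. The function $a$ decreases, $a(0)=y$, and $a(s)=y-s/a(s)$. By induction, the recurrence relation gives $a(k)\le H_{k+1}(y)/H_k(y)\le y$ for $0\le k<n$. Hence $0<H_n(y)\le y^n$, the polynomial $H_n$ increases on $[2\sqrt n,\iy)$, and
\begin{equation}\label{E3.3}
\log H_n(y)\ge\int_0^n\log a(s)\,ds=n\log a(n)+\frac{n^2}{2a(n)^2}.
\end{equation}
The integral is computed by parts, using $s=a(y-a)$.

We take $y=\sqrt n\,(R+1/R)$, so that $a(n)=R\sqrt n$, and put $x_0:=\sqrt{p/2}\,y$. By \eqref{E3.3}, $h_n\ge n^{n/2}R^ne^{n/(2R^2)}$ on $[x_0,\iy)$. Furthermore, $\g([x_0,\iy))\ge Cn^{-1/2}e^{-x_0^2/2}$. Since $p/q=2/(R^2+1)$, we have $x_0^2/(2q)=n/2+n/(2R^2)$. Therefore
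\begin{equation}\label{E3.4}
\|h_n\|_{L_q(\g)}\ge Cn^{-1/(2q)}(n/e)^{n/2}R^n.
\end{equation}

On the other hand, Cram\'er's inequality $|H_n(y)|\le C\sqrt{n!}\,e^{y^2/4}$ \cite[22.14.17]{AS} gives $|h_n(x)|^pe^{-x^2/2}\le C(n!)^{p/2}$ for all $x\in\R$. If $A=A(p)$ is large enough, then for $|x|\ge A\sqrt n$ we also have
\[
|h_n(x)|^p\le(2x^2/p)^{np/2}\le(n/e)^{np/2}e^{x^2/4}.
\]
We use the first bound for $|x|\le A\sqrt n$ and the second one elsewhere. With the Stirling formula this yields
\begin{equation}\label{E3.5}
\|h_n\|_{L_p(\g)}\le Cn^{1/4+1/(2p)}(n/e)^{n/2}.
\end{equation}
The lemma follows from \eqref{E3.4} and \eqref{E3.5}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.4}]
Let $s:=q/p\in(1,\iy]$, and let $s'$ be the conjugate exponent. For $0\le w\le r$ we define two functions on $\{-1,1\}$:
\[
Y_w(x):=\frac{(1+wrx)^2}{1+w^2},\qquad
\psi_w(x):=\frac{1+wx/r}{1+wrx}.
\]
The right-hand side of \eqref{E1.8} equals $\max_w\|Y_w\|_{L_s(\be)}^{1/p}$, and $\int\psi_wY_w\,d\be=1$.

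Let $f\in\GG_1(X)$ with $[f]\le1$, and put $Z(x):=\|f(r,x)\|^p$. Replacing $x$ by $-x$ if necessary, we assume that $Z(1)\ge Z(-1)$. Since $f(0,x)$ does not depend on $x$, Lemma \ref{L3.1} applies to $f_\pm:=f(\cdot,\pm1)$. It gives $\int\psi_wZ\,d\be\le1$ for all $w\in[0,r]$.

As $w$ runs from $0$ to $r$, the ratio $\psi_w(-1)/\psi_w(1)$ changes continuously from $1$ to $0$. So we can choose $w$ for which the H\"older inequality for $\psi_w$ and $Z$ is an equality. For this $w$,
\[
\|\psi_w\|_{L_{s'}(\be)}\|Z\|_{L_s(\be)}=\int\psi_wZ\,d\be
\le\int\psi_wY_w\,d\be\le\|\psi_w\|_{L_{s'}(\be)}\|Y_w\|_{L_s(\be)}.
\]
Since $\|Z\|_{L_s(\be)}=\|f(r,\cdot)\|^p_{L_q(\be)}$, we conclude that $\La^*(r)\le\max_w\|Y_w\|_{L_s(\be)}^{1/p}$.

Conversely, let $F(z,x):=(1+w^2)^{-1/p}(1+wzx)^{2/p}$. For $x=\pm1$ it has the form $h_0(z)+zxh_1(z)$ with $h_0,h_1\in H^\iy$. Moreover, $\|F(z,\cdot)\|_{L_p(\be)}=1$ on $\T$ and $|F(r,\cdot)|^p=Y_w$. By Lemma \ref{L2.1}, $\La(r)\ge\|Y_w\|_{L_s(\be)}^{1/p}$. This proves \eqref{E1.8}, and the limit relation follows from Theorem \ref{T1.3}.
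\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.1}]
Bonami's two-point inequality (\cite{Bon}; see also \cite[Ch.~9]{OD}) states that
\[
\|1+vx\|^2_{L_b(\be)}\le1+(b-1)v^2,\qquad v\in\R,\quad2\le b<\iy.
\]
We apply it with $b=2q/p=R^2+1$ and $v=w/R$. Then \eqref{E1.8} gives $\La^*(1/R)=1$ for $\mu=\be$, and \eqref{E1.5} becomes \eqref{E1.2}.

Next let $\mu=\sa$ and $P\in\PP_{n,m}(X)$. The substitution $x_j=\sum_{i=1}^N2^{-i}y_{ji}$, $1\le j\le m$, turns $P$ into a polynomial of degree at most $n$ in $mN$ variables. We apply \eqref{E1.2} to it with the measure $\be^{mN}$. The two integrals involved are midpoint Riemann sums for $\int\|P\|^q\,d\sa^m$ and $\int\|P\|^p\,d\sa^m$. Letting $N\to\iy$, we obtain \eqref{E1.2} for $\mu=\sa$.

Finally, let $v$ be the variance of $\mu$ and $S_m(x):=(mv)^{-1/2}\sum_{j=1}^mx_j$. Under $\mu^m$, the distribution of $S_m$ tends to $\g$, and its moments of every order are bounded in $m$. Hence $\|h_n(S_m)\|_{L_b(\mu^m)}\to\|h_n\|_{L_b(\g)}$ for $b=p$ and $b=q$. The lower estimate now follows from Lemma \ref{L3.2}.
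\end{proof}

\section{The $m$-dimensional Ball $\BB^m$.
Proof of Theorem \ref{T1.2}}\label{S4}
\noindent
In this section $0<p<q<\iy$ and $\la\ge0$. Let $\Gamma$ be the probability measure on $\R^m\times(0,\iy)$ with density proportional to $s^{2\la}e^{-(|x|^2+s^2)/2}$.

Let $Y$, $\eta$, and $\xi$ be independent random elements, where $Y$ has distribution $\g^m$, $\eta$ has distribution $\g$, and $\xi$ has the chi-square distribution with $2\la$ degrees of freedom ($\xi=0$ if $\la=0$). For $-1<t<1$ we define
\[
T_tF(x,s):=\mathbb E\,F\Big(tx+\sqrt{1-t^2}\,Y,\
\sqrt{\big(ts+\sqrt{1-t^2}\,\eta\big)^2+(1-t^2)\xi}\,\Big).
\]
For $t>0$ these operators form the product of the Ornstein--Uhlenbeck semigroup in $x$ and the Laguerre semigroup of parameter $\la-1/2$ in the variable $s^2/2$. In the time $\log(1/t)$ the generator is
\[
\Delta_x-(x,\nabla_x)+\partial_s^2+(2\la/s-s)\partial_s,
\]
and the invariant measure is $\Gamma$. We use the known hypercontractive inequality
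\begin{equation}\label{E4.1}
\|T_tF\|_{L_b(\Gamma)}\le\|F\|_{L_a(\Gamma)},\qquad
a>1,\quad b=1+(a-1)/t^2,\quad0<|t|<1.
\end{equation}
For the Gaussian factor it is Nelson's theorem \cite{N}. For the Laguerre factor with parameter at least $-1/2$, see \cite{GLLNU}. It also follows from the Bakry--\'Emery criterion \cite[Ch.~5]{BGL}, because the Hessian of $(|x|^2+s^2)/2-2\la\log s$ is bounded below by the identity matrix. Negative $t$ are covered by the identity $T_{-t}F(x,s)=T_tF(-x,s)$.

We also use the standard fact that a plurisubharmonic function which is even in one of its variables is a plurisubharmonic function of the square of this variable and the remaining variables.

\begin{proposition}\label{P4.1}
Let $u$ be plurisubharmonic on $\CC^{m+1}$ and even in the last variable. If $u(\zeta)-n\log(1+|\zeta|)$ is bounded above, then
\[
\|e^u\|_{L_q(\Gamma)}\le R^n\|e^u\|_{L_p(\Gamma)}.
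\]
\end{proposition}

\begin{proof}
We may assume that $\|e^u\|_{L_p(\Gamma)}=1$. Put $r:=1/R$ and
\[
t(z):=\frac{r(z+1/z)}{1+r^2}.
\]
Then $t(r)=1$ and $t(\T)\subset(-1,1)$. Since $\int z^{\pm2}\,d\omega_r=r^2$,
\begin{equation}\label{E4.2}
\int_\T t(z)^2\,d\omega_r(z)=\frac{2r^2}{1+r^2}=\frac pq.
\end{equation}

\textbf{Step 1.} The function $U(\zeta,w):=u(\zeta,\sqrt w)$ is plurisubharmonic on $\CC^m\times\CC$. We fix real $x,s,Y,\eta$ and $\xi\ge0$, and consider
\[
\frac12\sum_\pm U\big(tx\pm\tau Y,\ (ts\pm\tau\eta)^2+\tau^2\xi\big).
\]
This is a plurisubharmonic function of $(t,\tau)\in\CC^2$ that is even in $\tau$. After the substitution $\tau^2=1-t^2$ it becomes a subharmonic function $v(t)$ on $\CC$, possibly identically $-\iy$. We have $v(1)=u(x,s)$, and $v(t)-n\log(1+|t|)$ is bounded above.

Consequently, $v(t(z))+n\log|z|$ is subharmonic for $z\ne0$ and bounded above near the origin, so its singularity there is removable. The Poisson inequality at $z=r$ gives
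\[
u(x,s)\le n\log R+\int_\T v(t(z))\,d\omega_r(z).
\]
We take the expectation in $Y,\eta,\xi$. The positive parts are integrable by the growth condition, and the distribution of $(Y,\eta)$ is symmetric. Hence
\begin{equation}\label{E4.3}
u\le n\log R+\int_\T T_{t(z)}u\,d\omega_r(z)
\qquad\text{on }\R^m\times(0,\iy).
\end{equation}

\textbf{Step 2.} Let $0<|t|<1$, and let $a$ and $b$ be as in \eqref{E4.1}. By the Jensen inequality, $\exp((p/a)T_tu)\le T_te^{pu/a}$. Therefore
\[
\int\exp\big((pb/a)T_tu\big)\,d\Gamma\le\|e^{pu/a}\|_{L_a(\Gamma)}^b=1.
\]
As $a\to\iy$, we have $b/a\to t^{-2}$, and the Fatou lemma yields
\begin{equation}\label{E4.4}
\int\exp\big(pt^{-2}T_tu\big)\,d\Gamma\le1.
\end{equation}

\textbf{Step 3.} By \eqref{E4.2}, $(q/p)\,t(z)^2d\omega_r(z)$ is a probability measure. The function $t(z)$ vanishes at only two points of $\T$. So \eqref{E4.3} and the Jensen inequality give
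\[
R^{-nq}e^{qu}\le\int_\T\exp\big(p\,t(z)^{-2}\,T_{t(z)}u\big)\,
\frac qp\,t(z)^2\,d\omega_r(z).
\]
Integrating with respect to $\Gamma$ and using \eqref{E4.4}, we obtain $\int e^{qu}d\Gamma\le R^{nq}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.2}]
Let $P\in\PP_{n,m}(X)$. Proposition \ref{P4.1} with $u(x,s)=\log\|P(x)\|$ gives the first inequality in \eqref{E1.3}.

For the second one, we consider the homogeneous polynomial $\widetilde P(x,\rho):=\rho^nP(x/\rho)$. The function
\[
\frac1p\log\big(\|\widetilde P(x,\rho)\|^p+\|\widetilde P(x,-\rho)\|^p\big)
\]
is plurisubharmonic on $\CC^{m+1}$ and even in $\rho$. The substitution $\rho^2=\sum_{j=1}^mx_j^2+s^2$ turns it into a function $u(x,s)$ that satisfies the hypotheses of Proposition \ref{P4.1}. For real $(x,s)$ and $\rho=(|x|^2+s^2)^{1/2}$,
\[
e^{u(x,s)}=\rho^n\big(\|P(x/\rho)\|^p+\|P(-x/\rho)\|^p\big)^{1/p}.
\]
Polar coordinates show that $\rho$ and $x/\rho$ are independent under $\Gamma$, and that $x/\rho$ has the symmetric distribution $\nu_{m,\la}$. Since $(A^p+B^p)^{1/p}\ge(A^q+B^q)^{1/q}$ for $A,B\ge0$, we get
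\begin{align*}
\|e^u\|_{L_p(\Gamma)}&=2^{1/p}\|\rho^n\|_{L_p(\Gamma)}\|P\|_{L_p(\nu_{m,\la})},\\
\|e^u\|_{L_q(\Gamma)}&\ge2^{1/q}\|\rho^n\|_{L_q(\Gamma)}\|P\|_{L_q(\nu_{m,\la})}.
\end{align*}
Together with $\|\rho^n\|_{L_p(\Gamma)}\le\|\rho^n\|_{L_q(\Gamma)}$ and Proposition \ref{P4.1}, this gives the second inequality in \eqref{E1.3}.

The lower estimate for $\g^m$ is Lemma \ref{L3.2}. Under $\nu_{m,\la}$, the function $S_m(x):=\sqrt m\,x_1$ has density proportional to $(1-y^2/m)^{m/2+\la-1}$ on $[-\sqrt m,\sqrt m]$. So its distribution tends to $\g$ and its moments of every order are bounded in $m$. The lower estimate for the ball now follows from Lemma \ref{L3.2} by considering the polynomials $h_n(S_m)$.
\end{proof}

\section{One-Sided Estimates and Cubature Formulae.
Proof of Theorem \ref{T1.5}}\label{S5}

\begin{proof}[Proof of Theorem \ref{T1.5}]
(a) We may assume that $\int P\,d\nu=0$. Let $\de:=n^{-1/3}/2$, $p:=1$, and $q:=1/(1-\de)$. Since $\de\le1/2$,
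\[
\log R=\frac12\log\frac{1+\de}{1-\de}\le\de+\frac49\,\de^3.
\]
The H\"older inequality and Theorems \ref{T1.1} and \ref{T1.2} give
\[
\frac12\|P\|_{L_1(\nu)}=\int_{\{P>0\}}P\,d\nu
\le\nu\{P>0\}^\de\,\|P\|_{L_q(\nu)}
\le\nu\{P>0\}^\de\,2^\de R^n\|P\|_{L_1(\nu)}.
\]
Hence
\[
-\log\nu\{P>0\}\le\log2+\frac{\log2}\de+n+\frac49\,n\de^2\le n+3n^{1/3}.
\]

(b) We may assume that $E$ lies in the support of $\nu$. Consider the real polynomials of degree at most $n$ with zero mean as functions on this support, and let $P_1,\ldots,P_N$ be a basis of this space. The required formula exists if the origin belongs to the convex hull of the set $\{(P_1(x),\ldots,P_N(x)):x\in E\}$.

If it does not, then by the separation theorem some nontrivial linear combination $P$ of $P_1,\ldots,P_N$ is nonpositive on $E$. Then $\nu\{P>0\}\le1-\nu(E)$, which contradicts (a).

(c) Let $k:=\lfloor(n+1)/2\rfloor$, and let $y_k\ge0$ be the largest zero of $H_k$. It is known that $y_k=2\sqrt k+O(k^{-1/6})$ \cite[Sect.~6.32]{Sz}. Since $2k\ge n$, we have $y_k^2/2\ge n-Cn^{1/3}$.

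The polynomial $G(y):=H_k(y)^2/(y-y_k)$ has degree $2k-1\le n$, and $\int G\,d\g=0$ by orthogonality. Moreover,
\[
\g\{G\ge0\}=\g([y_k,\iy))\le\tfrac12e^{-y_k^2/2}.
\]
Let $S_m$ be the linear function used for $\nu$ in Section \ref{S3} or \ref{S4}, with $S_m(x):=x_1$ for $\nu=\g^m$. Put $P:=G(S_m)-\int G(S_m)\,d\nu$. As $m\to\iy$, the distribution of $P$ tends to that of $G$ under $\g$, which has no atoms. So for large $m$,
\[
\nu\{P\ge0\}<\exp\big(-n+Cn^{1/3}\big),
\]
and $P$ is not constant on the support of $\nu$. This proves the claim about (a). Since $P$ has zero mean, the set $E=\{P<0\}$ carries no positive cubature formula of degree $n$. This proves the claim about (b).
\end{proof}

\end{document}
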